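# Optimal rates, local asymptotic normality and efficient estimation for linear fractional stable motion

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine how accurately the Hurst index $H$, the stability index $\alpha$ and the scale of a linear fractional stable motion can be estimated from $n$ equally spaced observations. The results hold for all $0<\alpha<2$ and $0<H<1$ with $H\ne1/\alpha$. The minimax rate for $d=H-1/\alpha$ is $n^{1/\alpha}$, which is faster than the known rate $\sqrt n$. In the other two parameters the model is locally asymptotically normal, and we construct an estimator that attains the Hájek–Le Cam bound without knowing $d$. The main tool is a randomization that turns one long-memory sample into almost independent samples of almost the same total length.

## 1. Introduction

### The model

Fix a known $b\in\mathbb R$. Put $f_d(x)=x^d$ for $x>0$, $f_d(x)=b|x|^d$ for $x<0$, and $f_d(0)=0$. Linear fractional stable motion (LFSM) is
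$$X_t=\int\big(f_d(t-s)-f_d(-s)\big)\,dL_s,\qquad d=H-1/\alpha,$$
where $L$ is a Lévy process with $Ee^{iuL_1}=e^{-|\sigma u|^\alpha}$. The causal LFSM is $b=0$ and the well-balanced one is $b=1$. The parameter is $\theta=(\sigma,\alpha,d)$, with $\sigma>0$ and
$$(\alpha,d)\in\mathcal P=\{0<\alpha<2,\ 0<d+1/\alpha<1,\ d\neq0\}.$$
In particular $d<1/2$. We write $\vartheta=(\log\sigma,\alpha)$.

Let $P^n_\theta$ be the law of the increments $Y_k=X_k-X_{k-1}$, $1\le k\le n$. By self-similarity, observing $X_{k/n}$ gives the same model with scale $\sigma n^{-H}$. Our estimators are scale equivariant, so the results cover both sampling schemes.

### Previous results

Dang and Istas [7] estimate $H$ and $\alpha$ by negative power variations, at rates up to $\sqrt n$. Related wavelet and power variation methods appear in [2, 3, 13]. Mazur, Otryakhin and Podolskij [11] construct asymptotically normal estimators of all three parameters, and [10, 12] refine this work. The best rate in these papers is $\sqrt n$.

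Optimality has remained open. Mies and Podolskij [12, §1.2] note that "there is currently no statistical lower bound for estimation of the general lfsm". Local asymptotic normality (LAN) is known for Gaussian models [4, 6] and for stable Lévy motion [5]. Rates faster than $\sqrt n$ are known for discrete-time stable autoregressive and FARIMA models [1, 9], where a linear filter recovers the independent innovations. A sampled LFSM has no such filter and no tractable likelihood.

### New results

Fix a compact set $K\subset\mathcal P$. Estimators may depend on $K$. Let $S_n$ be the score of $P_\theta^n$ with respect to $\vartheta$, at fixed $d$. The Fisher information per observation, $I_n(\alpha,d)=n^{-1}ES_nS_n^T$, does not depend on $\sigma$.

**Theorem 1 (LAN).** For every $(\alpha,d)\in\mathcal P$, the matrices $I_n(\alpha,d)$ converge to a positive definite matrix $I=I(\alpha,d)$. Under $P^n_{\vartheta,d}$, for every $h\in\mathbb R^2$,
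$$\log\frac{dP^n_{\vartheta+h/\sqrt n,\,d}}{dP^n_{\vartheta,d}}=\frac{h\cdot S_n}{\sqrt n}-\frac12h^TIh+o_P(1),\qquad \frac{S_n}{\sqrt n}\Rightarrow\mathcal N(0,I).$$

**Theorem 2 (the rate $n^{1/\alpha}$).** There are $c,C>0$ such that the following hold for all $\sigma>0$ and $(\alpha,d),(\alpha,d')\in K$.

(a) An explicit scale-invariant estimator $\hat d$ satisfies
$$P^n_\theta\big(n^{1/\alpha}|\hat d-d|>t\big)\le C(t^{-c}+n^{-c}),\qquad t\ge1.$$

(b) $\mathrm{TV}(P^n_{\sigma,\alpha,d},P^n_{\sigma,\alpha,d'})\le C\,(n|d-d'|^\alpha)^{1/2+c}$.

By (b), values of $d$ at distance $o(n^{-1/\alpha})$ cannot be distinguished. So $n^{1/\alpha}$ is the exact minimax rate, whether or not $\sigma$ and $\alpha$ are known.

**Theorem 3 (efficiency).** There is a randomized estimator $\hat\vartheta$, which does not use $d$, with the following property. Let $(\alpha_n,d_n)\in K$ satisfy $\alpha_n-\alpha=O(n^{-1/2})$ and $d_n-d=O(n^{-1/\alpha})$, and let $\sigma_n>0$ be arbitrary. Then, under $P^n_{\theta_n}$,
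$$\sqrt n(\hat\vartheta-\vartheta_n)\Rightarrow\mathcal N\big(0,I(\alpha,d)^{-1}\big).$$

Theorem 1 and the local asymptotic minimax theorem [15, Ch. 8] give
$$\lim_{M\to\infty}\liminf_n\sup_{|h|\le M}E_{\vartheta+h/\sqrt n,\,d}\ w\big(\sqrt n(T_n-\vartheta)-h\big)\ge E\,w\big(\mathcal N(0,I^{-1})\big)$$
for every bowl-shaped loss $w$ and all estimators $T_n$, including those that know $d$. Theorem 3 attains this bound for bounded continuous $w$.

Put $v=(I^{-1})_{22}$ and $\hat H=\hat d+1/\hat\alpha$. The delta method gives the following table.

| Quantity | Optimal rate | Optimal asymptotic variance |
|---|---|---|
| $\alpha$ | $\sqrt n$ | $v$ |
| $H$ | $\sqrt n$ | $v/\alpha^4$ |
| $\log\sigma$, spacing $1$ | $\sqrt n$ | $(I^{-1})_{11}$ |
| $\log\sigma$, spacing $1/n$ | $\sqrt n/\log n$ | $v/\alpha^4$ |
| $d$, or either index when the other is known | $n^{1/\alpha}$ | not determined here |

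The last row also uses that changes of $\vartheta$ of size $o(n^{-1/2})$ are undetectable; see (3.4).

Theorems 1 and 3 rest on the following result.

**Theorem 4 (decoupling).** There is $\varepsilon_0=\varepsilon_0(K,b)>0$ with the following property. Fix $0<\varepsilon'<\varepsilon\le\varepsilon_0$. For any integers $n_1,\dots,n_k\in[N^{1-\varepsilon},N^{1-\varepsilon'}]$ with $\sum n_j\le N-4N^{1-\varepsilon'/2}$, there is a scale-equivariant Markov kernel $\mathcal T$ such that
$$\sup_{\sigma>0,\ (\alpha,d)\in K}\mathrm{TV}\big(\mathcal TP_\theta^N,\ P_\theta^{n_1}\otimes\dots\otimes P_\theta^{n_k}\big)\le CN^{-c}.$$
The constants $c,C>0$ depend only on $K,b,\varepsilon,\varepsilon'$.

The idea is that dependence between long blocks comes mainly from a few large jumps of $L$. We estimate those jumps, subtract their effect on the other blocks, and hide the remaining dependence under freshly simulated noise.

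We do not obtain a closed formula for $I$, and the efficient estimator is not designed for fast computation.

## 2. Tools

Constants are uniform on $K$, which we enlarge slightly when parameters are perturbed. Sample sizes are taken large. By equivariance we may take the true scale to be $\sigma=1$. Put
$$\beta=\alpha/2,\qquad g_d(x)=f_d(x)-f_d(x-1),\qquad \mathbf g_s=\mathbf g_s^d=(g_d(k-s))_{k=1}^n .$$
We write $\mathrm{Hel}(P,Q)=\|\sqrt p-\sqrt q\|_2$, so that $\mathrm{TV}\le\mathrm{Hel}\le\sqrt{2\,\mathrm{TV}}$.

We use LePage's conditionally Gaussian representation (see [14]). Let $(\tau_i,U_i)$ be a unit Poisson process on $\mathbb R\times(0,\infty)$, and let $Z_i$ be independent standard normal variables. Set
$$A_i=e^\rho U_i^{-\gamma},\qquad J_i=\sqrt{A_i}Z_i,\qquad\gamma=2/\alpha,\qquad e^\rho=2\sigma^2\Gamma(1-\beta)^{-\gamma}.$$
The $(\tau_i,J_i)$ are the jumps of $L$, with intensity proportional to $ds\,|x|^{-1-\alpha}dx$. Given $(\tau_i,U_i)_i$, the vector $Y=\sum J_i\mathbf g_{\tau_i}$ is centered Gaussian with covariance
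$$\Sigma=\sum_iA_i\,\mathbf g_{\tau_i}\mathbf g_{\tau_i}^T .$$
The map $\vartheta\mapsto\xi=(\rho,\gamma)$ is a diffeomorphism whose Jacobian depends only on $\alpha$. We prove Theorems 1 and 3 in the coordinates $\xi$, keeping the notation $S_n,I_n,I$.

Let $y_i$ be conditionally independent symmetric vectors in a Euclidean space. Discarding terms of norm greater than $t$ and applying Chebyshev's inequality gives
$$P\Big(\big\|\sum y_i\big\|>t\Big)\le E\sum\min(1,\|y_i\|^2/t^2).\tag{2.1}$$
The same bound holds for $P(\sum\|y_i\|^2>t^2)$. Consequently, for deterministic vectors $z_s$ and $\alpha<p\le2$,
$$P\Big(\big\|\sum J_iz_{\tau_i}\big\|>t\Big)\le \frac C{t^{\alpha}}\int\|z_s\|^\alpha ds,\qquad P\Big(\big\|\sum_{|J_i|\le R}J_iz_{\tau_i}\big\|>t\Big)\le \frac{C_pR^{p-\alpha}}{t^{p}}\int\|z_s\|^pds.\tag{2.2}$$

Pinsker's inequality gives the standard Gaussian bounds
$$\mathrm{TV}\big(\mathcal N(0,\Sigma),\mathcal N(y,\Sigma)\big)\le|\Sigma^{-1/2}y|,\qquad\mathrm{TV}\big(\mathcal N(0,\Sigma),\mathcal N(0,\Sigma')\big)\le C\|\Sigma^{-1/2}\Sigma'\Sigma^{-1/2}-\mathrm{Id}\|_{HS}.\tag{2.3}$$
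Suppose $\Sigma=\sum y_iy_i^T$ and $\Sigma'=\sum y_i'y_i'^T$, and put $x^2=\sum|\Sigma^{-1/2}(y_i'-y_i)|^2$. The Hilbert–Schmidt norm in (2.3) is then at most $2x+x^2$, so
$$\mathrm{TV}\big(\mathcal N(0,\Sigma),\mathcal N(0,\Sigma')\big)\le C\min(1,x).\tag{2.4}$$

Finally, define
$$w_n(s)=\begin{cases}\operatorname{dist}(s,\mathbb Z)^{\min(d,0)-\eta},&s\in[-n,2n],\\ (|s|/n)^{d-1+\eta},&\text{otherwise.}\end{cases}$$
Since $d\alpha>-1$ and $(1-d)\alpha>1$, we can fix $\eta\in(0,1/8)$ so small that $4\eta<\alpha<2-2\eta$ on $K$ and
$$\int w_n^p\le Cn,\qquad\int|g_d|^p\le C\qquad\text{for }|p-\alpha|\le2\eta.\tag{2.5}$$

## 3. Information bounds

**Lemma 1.** The matrix $\Sigma$ is almost surely invertible. For $1\le p<\infty$ put $[y]_p=\big\||\Sigma^{-1/2}y|\big\|_{L^p}$. Then, for $|d'-d|\le\eta/2$,
$$[y]_p\le C_pn|y|,\qquad[\mathbf g_s]_p\le C_pw_n(s),\qquad[\mathbf g^{d'}_s-\mathbf g_s]_p\le C_p|d'-d|\,w_n(s).$$

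*Proof.* For $v\in\mathbb R^n$ put $v_0=v_{n+1}=0$ and $c_k=v_k-v_{k+1}$. Define
$$F_v(s)=v\cdot\mathbf g_s=\sum_{k=0}^nc_kf_d(k-s),\qquad\|v\|_*^2=\sum_{j\in\mathbb Z}\int_{1/3}^{2/3}F_v(j-u)^2du .$$
Let $a=d+1$ if $d>-3/4$, and $a=0$ otherwise. Then $0\le a<3/2$ and $d+\frac12-a\le-\frac14$.

*Step 1: spectral bounds.* For $0<|\lambda|\le\pi$ let
$$\Phi(\lambda,u)=(1-e^{-i\lambda})^{-1}\sum_kg_d(k+u)e^{-ik\lambda}.$$
This is the Abel sum of $\sum f_d(k+u)e^{-ik\lambda}$. We claim that
$$\int_{1/3}^{2/3}|\Phi|^2du\ge c|\lambda|^{-2a},\qquad\sup_{1/3\le u\le2/3}|\partial_u\Phi|\le C|\lambda|^{-a}.\tag{3.1}$$
If $d<0$, then $\sum|f_d'(k+u)|\le C$, so $\partial_u\Phi$ is bounded. If $d>0$, then $\sum|g_d'(k+u)|\le C$, so $|\partial_u\Phi|\le C/|\lambda|$. This proves the second bound.

The function $\partial_u\Phi$ is jointly continuous in $(\lambda,u,d)$, including at $\lambda=0$ when $d<0$. It is analytic in $u\in(0,1)$, and the term $du^{d-1}$ makes it unbounded as $u\downarrow0$. Hence $\Phi(\lambda,\cdot)$ has positive variance on $[1/3,2/3]$. This variance depends only on $\partial_u\Phi$. Compactness gives the first bound when $d\le-3/4$, and also when $\lambda$ stays away from zero.

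In the remaining case we use the expansion of the Lerch function [8, §1.11(8)]:
$$\sum_{k\ge0}(k+u)^de^{-i\lambda(k+u)}=\Gamma(1+d)(i\lambda)^{-d-1}+O(1)\qquad(\lambda\to0).$$
It gives $|\Phi|=\Gamma(1+d)\,|1+be^{i\pi(d+1)}|\,|\lambda|^{-d-1}+O(1)$. Since $|1+be^{i\pi(d+1)}|\ge|\sin\pi d|\ge c$, (3.1) follows.

By Parseval's identity, with $\hat c$ the Fourier series of $(c_k)$,
$$\int_{-\pi}^\pi|\hat c|^2|\lambda|^{-2a}d\lambda+\sum_j\int_{1/3}^{2/3}F_v'(j-u)^2du\le C\|v\|_*^2.\tag{3.2}$$

*Step 2: sampling.* Split each interval $j-[1/3,2/3]$ into equal pieces $Q$. In each piece select the Poisson point $(\tau_Q,U_Q)$ with the smallest $U$. We have
$$\int_QF_v^2\le2|Q|F_v(\tau_Q)^2+2|Q|^2\int_QF_v'^2 .$$
If $|Q|$ is a small enough constant, summing and using (3.2) gives $\|v\|_*^2\le C\sum_QF_v(\tau_Q)^2$.

Let $|y|^*=\sup\{v\cdot y:\|v\|_*\le1\}$. By duality there are numbers $b_Q$, determined by $y$ and the selected locations, such that $v\cdot y=\sum b_QF_v(\tau_Q)$ for all $v$ and $\sum b_Q^2\le C(|y|^*)^2$. Since $v^T\Sigma v\ge\sum A_QF_v(\tau_Q)^2$, the matrix $\Sigma$ is invertible and
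$$y^T\Sigma^{-1}y\le\sum_Qb_Q^2/A_Q .$$
The $U_Q$ are exponential and independent of the locations, so the $1/A_Q$ have all moments. Minkowski's inequality, conditionally on the locations, gives $[y]_p\le C_p|y|^*$.

*Step 3: dual norms.* By (3.2), $|v|\le n|c|\le Cn\|v\|_*$. This gives the first assertion.

Let $\psi$ be supported in an interval of length $O(R)$, with $R\ge1$ and $|\psi|+R^2|\psi''|\le M$. Use Cauchy–Schwarz, (3.2) and the inequality $|\lambda|^{2a}\le R^{-2a}(1+R^4\lambda^4)$ to get
$$\Big|\sum c_k\psi(k)\Big|\le CMR^{1/2-a}\|v\|_*.\tag{3.3}$$

Let $f$ be $f_d$, or the derivative $\partial_{d''}f_{d''}$ at some $d''$ with $|d''-d|\le\eta/2$. It remains to show that $|\sum c_kf(k-s)|\le Cw_n(s)\|v\|_*$.

For $s\in[-n,2n]$, decompose $f(\cdot-s)$ by a smooth dyadic partition of unity. The terms with $|k-s|\le2$ contribute at most $Cw_n(s)|c|$. The piece at distance $R=2^j$ has $M\le CR^{d+\eta}$. The bounds (3.3) are summable because $d+\eta+\frac12-a<-\frac18$.

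For other $s$, use $\sum c_k=0$ to replace $f(x-s)$ by $f(x-s)-f(-s)$. Multiply by a smooth cutoff equal to one on $[0,n]$ and supported in $[-n/2,3n/2]$. Then (3.3) applies with $R=n$ and $M=Cn|s|^{d-1+\eta}$, and gives the required bound. ∎

**Lemma 2.** The density $p$ of $P^n_\theta$ is smooth in $\xi$. Its derivatives in any unit direction $e$ satisfy
$$E(p'/p)^4+E(p''/p)^2\le Cn^2 .$$
Consequently $I_n\le C$, $\int|p''|\le Cn$, and for $0<t\le1$,
$$\mathrm{Hel}\big(P^n_{\xi,d},P^n_{\xi+te/\sqrt n,\,d}\big)=\tfrac t2(e^TI_ne)^{1/2}+O(t^2).\tag{3.4}$$

*Proof.* The derivative of $\log A_i$ is $D_i=e_1-e_2\log U_i$. Put $o_i=\sqrt{A_i}\,\Sigma^{-1/2}\mathbf g_{\tau_i}$ and $\pi_i=|o_i|^2$. Then $\sum o_io_i^T=\mathrm{Id}$, so $\pi_i\le1$ and $\sum\pi_i=n$.

Deleting the $i$th Poisson point only increases $\Sigma^{-1}$. Hence the Mecke formula, Lemma 1 and (2.5) give, for every $j$,
$$E\sum_i\pi_i|D_i|^j\le C_j\int\!\!\int_0^\infty E\min\big(1,u^{-\gamma}|\Sigma^{-1/2}\mathbf g_s|^2\big)(u^\eta+u^{-\eta})\,du\,ds\le C_j\sum_\pm\int w_n^{\alpha(1\pm\eta)}\le C_jn .$$
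The normalized derivatives $M_j=\Sigma^{-1/2}\Sigma^{(j)}\Sigma^{-1/2}=\sum D_i^jo_io_i^T$ satisfy $\|M_j\|_{HS}^2\le\sum\pi_iD_i^{2j}$. Jensen's inequality with weights $\pi_i/n$ then gives $E\|M_j\|_{HS}^{2r}\le C_{j,r}n^r$.

Let $l$ be the conditional Gaussian log-density and $Z=\Sigma^{-1/2}Y$. Then
$$l'=\tfrac12(Z^TM_1Z-\operatorname{tr}M_1),\qquad l''=\tfrac12(Z^TM_2Z-\operatorname{tr}M_2)-Z^TM_1^2Z+\tfrac12\operatorname{tr}M_1^2 .$$
Thus $El'^4+El''^2\le Cn^2$.

Each $\xi$-derivative of the conditional density is bounded by $(\det\Sigma)^{-1/2}$ times a polynomial in the $\|M_j\|_{HS}$. These bounds have locally bounded moments, so we may differentiate under the expectation. This gives $p'/p=E[l'\mid Y]$ and $p''/p=E[l''+l'^2\mid Y]$, and the first claim follows. It implies $\|(\sqrt p)''\|_2\le Cn$, and Taylor's formula in $L^2$ gives (3.4). ∎

**Proof of Theorem 2(b).** We may assume $z=n|d'-d|^\alpha\le1$ and $|d'-d|\le\eta/2$. Put
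$$x_i=A_i\,|\Sigma^{-1/2}(\mathbf g^{d'}_{\tau_i}-\mathbf g_{\tau_i})|^2 .$$
Delete the $i$th point from $\Sigma$ and apply the Mecke formula and Lemma 1. This gives $E\#\{i:x_i>t\}\le Czt^{-\beta}$, and hence $E\sum x_i1_{x_i\le t}\le Czt^{1-\beta}$. By (2.4), the total variation distance is at most
$$Czt^{-\beta}+C(zt^{1-\beta})^{1/2}.$$
Take $t=z^{1/4}$. ∎

The next lemma uses infinite divisibility: a small change of $\alpha$ can almost be produced by adding independent noise, and adding noise cannot increase information.

**Lemma 3.** If two sequences in $K$ satisfy $|\alpha_n-\alpha_n'|\le n^{-1/4}$ and $n^{1/\alpha_n}|d_n-d_n'|\to0$, then $I_n(\alpha_n,d_n)-I_n(\alpha_n',d_n')\to0$.

*Proof.* It suffices to show that, for fixed $e$ and $t$, the left side of (3.4) changes by $o(1)$. We can then let $t\downarrow0$. Theorem 2(b) handles the change of $d$, so we fix $d$.

The left side of (3.4) does not depend on $\rho$. We may therefore compare $\xi=(\rho,\gamma)$ with $\xi'=(\rho+n^{-1/5},\gamma')$.

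The intensity of the $A_i$ has density $\beta e^{\beta\rho}x^{-1-\beta}$. Denote this density by $\nu_0,\nu_1,\nu_0',\nu_1'$ at $\xi$, $\xi+te/\sqrt n$, $\xi'$, $\xi'+te/\sqrt n$, respectively. Let $Q[\nu]$ be the law of $Y$ when the intensity is $\nu$. Then $Q[\nu+\nu']=Q[\nu]*Q[\nu']$.

Let $\mathcal R=[n^{-12/\eta},n^{12/\eta}]$ and $\mu=(\nu_0'-\nu_0)1_{\mathcal R}$. Since $n^{-1/5}\gg n^{-1/4}\log n$, we have $\mu\ge0$. Define $\tilde\nu_j=\nu_j+\mu$ on $\mathcal R$ and $\tilde\nu_j=\nu_j'$ off $\mathcal R$. Bounding a mixed second difference gives
$$|\tilde\nu_j/\nu_j'-1|\le\delta:=Cn^{-7/10}\log^2n .$$
Couple the $A_i$ for $\tilde\nu_j$ and $\nu_j'$ by applying the two inverse tail functions to the same $U_i$. Their ratios are $1+O(\delta)$, so the covariance matrices agree up to a factor $1+O(\delta)$ as quadratic forms. By (2.3),
$$\mathrm{TV}(Q[\tilde\nu_j],Q[\nu_j'])\le C\delta\sqrt n\to0 .$$

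Let a bar denote restriction to the complement of $\mathcal R$. Apply (2.1), bounding $\min(1,x)$ by $x^{\beta+\eta/2}$ for the small $A_i$ and by $x^{\beta-\eta/2}$ for the large $A_i$. Under $Q[\bar\nu_j]$ or $Q[\bar\nu_j']$ this gives $P(|Y_k|>n^{-2})\le Cn^{-2}$. So $|Y|\le n^{-3/2}$ with probability tending to one. By Lemma 1 and (2.3), adding such independent noise changes each of $Q[\nu_j],Q[\nu_j']$ by $o(1)$ in total variation.

Now $\nu_j+\mu+\bar\nu_j'=\tilde\nu_j+\bar\nu_j$. Hence $\mathrm{TV}(Q[\nu_j]*Q[\mu],Q[\nu_j'])\to0$ for $j=0,1$. Convolution contracts the Hellinger distance, so
$$\mathrm{Hel}(Q[\nu_0'],Q[\nu_1'])\le\mathrm{Hel}(Q[\nu_0],Q[\nu_1])+o(1).$$
Exchanging $\gamma$ and $\gamma'$ gives the reverse inequality. ∎

## 4. Large jumps and preliminary estimators

In this section the sample size is $N$. We first show that three consecutive values of the response to one jump determine the size of the jump and $d$. Put
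$$\Psi(x,d)=(g_d(x),g_d(x+1),g_d(x+2)).$$

**Lemma 4.** Let $x,x'$ range over a compact subset of $(1,\infty)$, and $d,d'$ over a compact subset of $(-\infty,1)\setminus\{0\}$. Then, for all real $J,J'$,
$$|J-J'|+|J||d-d'|\le C\,|J\Psi(x,d)-J'\Psi(x',d')| .$$

*Proof.* Since $g_d(x)=d\int_0^1(x-t)^{d-1}dt$,
$$Jg_d(x+j)=\frac{Jd}{\Gamma(1-d)}\int_0^\infty e^{-js}\,e^{-xs-d\log s}\,\frac{e^s-1}s\,ds .$$
A nontrivial linear combination of $1,s,\log s$ has at most two zeros. So a nonzero difference of two functions of the form $C_0e^{-xs-d\log s}$ changes sign at most twice. The same holds for a directional derivative of such a function in $(C_0,x,d)$.

A nonzero continuous function with at most two sign changes cannot be orthogonal to $1,e^{-s},e^{-2s}$, because some polynomial of degree at most two in $e^{-s}$ has the same signs. Thus $(J,x,d)\mapsto J\Psi(x,d)$ is an injective immersion on $\{J\ne0\}$. It is therefore bi-Lipschitz on compact subsets.

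By homogeneity, assume $\max(|J|,|J'|)=1$. If $\min(|J|,|J'|)$ is small, the right side is bounded below because $|\Psi|\asymp1$. Otherwise the bi-Lipschitz bound applies. ∎

Let $G(s)=\max_{k\in\mathbb Z}|g_d(k-s)|$. This function is 1-periodic, satisfies $G\ge c_0>0$, and has $\int_0^1G^{\alpha+\eta}\le C$. The *height* of a jump $(\tau,J)$ is $|J|G(\tau)$. The mean number of jumps per unit time with height above $t$ is a constant multiple of $t^{-\alpha}$.

Fix an integer $m$ such that $|g_d(x)|\le c_0/4$ for $|x|\ge m$, uniformly on $K$. Call $k$ a *peak above $T$* if $|Y_k|\ge T$ and $|Y_k|$ is maximal among the observations within distance $\sqrt N/2$. Ties have probability zero.

**Lemma 5.** There are $\chi\in(0,1/50]$ and an event of probability at least $1-CN^{-c}$ on which the following holds for all $T\ge\frac12N^{1/\alpha-\chi/2}$. The peaks $k$ above $T$ correspond injectively to jumps $(\tau,J)$ with $\tau\in[\sqrt N,N-\sqrt N]$, $|k-\tau|\le m$, and
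$$|Y_j-Jg_d(j-\tau)|\le N^{1/\alpha-\chi}\qquad\text{for }|j-\tau|\le\sqrt N.\tag{4.1}$$
Every jump in $[0,N]$ of height at least $2T$ corresponds to such a peak.

*Proof.* Put $\lambda=1/25$ and $\chi=\lambda\min_K(2-\alpha)/4$. Call a jump *notable* if $\tau\in[-N,2N]$ and its height exceeds $r=N^{1/\alpha-\lambda}$. By counting points and pairs in expectation, the following hold outside an event of probability $CN^{-c}$:

- There are at most $N^{3\lambda}$ notable jumps, each with $|J|\le N^{1/\alpha+\lambda}$.
- They are more than $2\sqrt N$ away from each other and from $0$ and $N$.
- No jump outside $[-N,2N]$ has $|J|\max_{1\le j\le N}|g_d(j-\tau)|>r$.

The jumps that are neither notable nor of this last kind contribute to each $Y_j$ a centered variable of variance at most $Cr^{2-\alpha}$. By Chebyshev's inequality and a union bound, all $N$ of these contributions are at most $\frac12N^{1/\alpha-\chi}$, except with probability $CN^{2\chi-\lambda(2-\alpha)}$.

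Notable jumps farther than $\sqrt N$ from $j$ contribute at most $CN^{1/\alpha+4\lambda-1/4}$, since $|g_d(x)|\le C|x|^{-1/2}$ for $|x|\ge2$. So (4.1) holds around each notable jump, and $|Y_j|\le N^{1/\alpha-\chi}$ elsewhere.

A peak $k$ therefore lies within $\sqrt N$ of a notable jump with $|Jg_d(k-\tau)|\ge T/2$. The decay of $g_d$ forces $|k-\tau|\le CN^{1/10}$. Compare $Y_k$ with the observation at which $G(\tau)$ is attained. This gives
$$|Jg_d(k-\tau)|\ge|J|G(\tau)-2N^{1/\alpha-\chi}>|J|c_0/4,$$
so $|k-\tau|<m$. Distinct peaks cannot share a jump.

Conversely, near a jump of height at least $2T$, the same comparison shows that the largest $|Y_j|$ occurs within distance $m$ and is a peak above $T$. ∎

At a peak $k$, fit $J\Psi(x,d)$ to $(Y_{k+m+2},Y_{k+m+3},Y_{k+m+4})$ by least squares. Here $J\in\mathbb R$, $x\in[2,2m+2]$, and $d$ ranges over the projection of $K$. By Lemmas 4 and 5, the fitted size satisfies
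$$|\hat J-J|\le CN^{1/\alpha-\chi}.\tag{4.2}$$
**Define $\hat d$ as the fitted value of $d$ at the index of the largest $|Y_k|$.** Use a default value if the three observations are not all available.

**Proof of Theorem 2(a).** Let $1\le M\le N^\chi$ and $y=M^{-\eta/4}$. Except with probability $\exp(-cy^{-\alpha})$, some jump in $[0,N]$ has height at least $2yN^{1/\alpha}$. On the event of Lemma 5, the largest observation then corresponds to a jump of height at least $yN^{1/\alpha}$.

Consider the jumps in $[0,N]$ of height at least $yN^{1/\alpha}$ for which
$$G(\tau)>M\qquad\text{or}\qquad\max_{|j-\tau|\le2m+4}|Y_j-Jg_d(j-\tau)|>M .$$
By the Mecke formula, their expected number is at most $Cy^{-\alpha}(M^{-\eta}+M^{-\alpha})\le CM^{-\eta/2}$. If there is none, the selected jump has $|J|\ge yN^{1/\alpha}/M$, and Lemma 4 gives $|\hat d-d|\le CM^3N^{-1/\alpha}$. This proves the bound for $t\le N^{3\chi}$. Larger $t$ follow by monotonicity. ∎

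For the other parameters we use a positive-power version of the two-moment method of [7].

**Lemma 6.** There is a scale-equivariant estimator $\tilde\vartheta$ with
$$P\big(\sqrt N|\tilde\vartheta-\vartheta|>t\big)\le C(t^{-c}+N^{-c}),\qquad t\ge1.$$
Moreover, $I_N\ge c\,\mathrm{Id}$ for large $N$.

*Proof.* Let $W_k=\int h_d(k-s)\,dL_s$ be the differences of $X$ of a fixed large order $r$. Since $h_d(x)=O(|x|^{d-r})$ at infinity, Cauchy–Schwarz gives
$$\varrho_k:=\int|h_d(s)h_d(s+k)|^{\beta}ds\le Ck^{(H-r)\beta}.$$
As in [13], the inequality $\big||x+y|^\alpha-|x|^\alpha-|y|^\alpha\big|\le C|xy|^\beta$ implies
$$|\operatorname{Cov}(\cos tW_0,\cos t'W_k)|\le C|tt'|^\beta\varrho_k .$$
By Cauchy–Schwarz, this covariance is also at most $C\min(1,|t|^\beta)\min(1,|t'|^\beta)$.

Fix $0<p_1<p_2<\min_K\beta$. Take the geometric mean of these two bounds, with weight $p_1/2$ on the first, and use $|x|^p=c_p\int(1-\cos tx)|t|^{-1-p}dt$. For $p\in\{p_1,p_2\}$ we obtain
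$$|\operatorname{Cov}(|W_0|^p,|W_k|^p)|\le C\varrho_k^{p_1/2}.$$
For large $r$ this is summable. The empirical means of $|W_k|^p$ therefore have variance $O(1/N)$. Their expectations are
$$\mu_p=c_p'\,(\sigma\|h_d\|_\alpha)^p\,\Gamma(1-p/\alpha).$$

The difference $p_2^{-1}\log\mu_{p_2}-p_1^{-1}\log\mu_{p_1}$ depends only on $\alpha$. Its derivative is nonzero because $\log\Gamma$ is strictly convex. Inverting the empirical version estimates $\alpha$ with the required accuracy. We then estimate $\sigma$ from $\mu_{p_1}$, inserting $\hat d$ for $d$. The quantity $\|h_d\|_\alpha$ is smooth in $\alpha$ and Hölder of order $\min(\alpha,1)$ in $d$. Since $\min(\alpha,1)/\alpha>1/2$, Theorem 2(a) gives the required bound.

The Jacobian of $\vartheta\mapsto(\mu_{p_1},\mu_{p_2})$ is uniformly nonsingular. The Cramér–Rao inequality for the two empirical means gives $I_N\ge c\,\mathrm{Id}$. ∎

We call $(\tilde\vartheta,\hat d)$ the *pilot estimator*. If $(\tilde\alpha,\hat d)$ leaves a fixed compact neighborhood of $K$ in $\mathcal P$, we replace it by a default point.

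## 5. Decoupling

### 5.1. Distant noise hides smooth errors

Let $\sqrt N\le\ell\le n\le N$, and fix an integer $q\ge1$. The symbol $\Lambda$ denotes a factor $(\log N)^C$, where $C$ may depend on $q$ and change from line to line. Put $r=r(s)=\operatorname{dist}(s,[0,n])$ and
$$\Xi=\sum_{r(\tau_i)\ge\ell}A_i\,\mathbf g_{\tau_i}\mathbf g_{\tau_i}^T+N^{-4}\mathrm{Id},\qquad\|y\|_\Xi=|\Xi^{-1/2}y|,\qquad\omega(r)=r^{-1/\alpha}(1+r/n)^{(H-1)/2}.$$
Call the integers $\lfloor jn/q\rfloor$, $0\le j\le q$, the *nodes*. For $y\in\mathbb R^n$, let $\Pi y$ be the polynomial sequence of degree less than $q$ whose partial sums agree with those of $y$ at the nodes.

**Lemma 7.** With probability at least $1-C/N$, the following hold for all $s$ with $r\ge\ell$, all $|d'-d|\le N^{-1/4}$, and all $y$:

(a) $\|\mathbf g_s\|_\Xi+r\|\partial_s\mathbf g_s\|_\Xi+N^{1/4}\|\mathbf g_s^{d'}-\mathbf g_s\|_\Xi\le\Lambda\,\omega(r)$.

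(b) $\|\Pi y\|_\Xi\le\Lambda n^{-H}\max_{j\text{ a node}}|y_1+\dots+y_j|$.

(c) If $r\ge4n$, then $\|\mathbf g_s-\Pi\mathbf g_s\|_\Xi\le\Lambda r^{-1/\alpha}(n/r)^q$.

*Proof.* We treat $s=-r<0$. The other side follows by reflection if $b\neq0$, and is trivial if $b=0$.

We have $\|y\|_\Xi=\sup\{v\cdot y:v^T\Xi v\le1\}$. For such $v$,
$$|v|\le N^2,\qquad|F_v(\tau_i)|\le CU_i^{1/\alpha}\quad\text{whenever }r(\tau_i)\ge\ell.\tag{5.1}$$
Take $p=\lceil C_1\log N\rceil$ with $C_1$ large. Markov's inequality says that a polynomial $P$ of degree $p$ on an interval $Q$ satisfies $\|P'\|_\infty\le2p^2\|P\|_\infty/|Q|$. In particular, if we choose one point in each of $8p^2$ equal parts of $Q$, then $\|P\|_\infty$ is at most twice the largest value of $|P|$ at those points.

*Distances up to $4n$.* Consider a dyadic interval $r\in[r_0,2r_0]$ with $\ell\le r_0\le4n$. The function $F_v(-r)$ is holomorphic and bounded by $N^C$ on the disc with center $3r_0/2$ and radius $r_0$. On the interval, its Taylor polynomial of degree $p$ approximates it and its derivative within $N^C2^{-p}$. This is negligible for large $C_1$.

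Except with probability $Ce^{-c\log^2N}$, each of the $8p^2$ parts of each dyadic interval contains a Poisson point with $U_i\le\Lambda/r_0$. By (5.1) and Markov's inequality,
$$|F_v(-r)|+r|F_v'(-r)|\le\Lambda r^{-1/\alpha}.$$

*Distances beyond $4n$.* Put $z=n/r$ and
$$\phi(z)=r^{1-d}F_v(-r)=d\sum_kv_k\int_0^1\Big(1+z\frac{k-t}n\Big)^{d-1}dt .$$
This function is holomorphic and bounded by $N^C$ on $|z|\le1/2$. Split $[0,1/4]$ into $8p^2$ equal parts. The upper half of each part corresponds to an $r$-interval of length at least $n/\Lambda$, on which $r\le\Lambda n$. With the same probability as before, each such interval contains a point with $U_i\le\Lambda/n$. At that point $|\phi|\le\Lambda n^{1-H}$. Polynomial approximation and Markov's inequality give
$$|\phi^{(j)}(z)|\le\Lambda n^{1-H}\qquad(0\le z\le1/4,\ 0\le j\le q).\tag{5.2}$$

Together, the two ranges yield
$$\|\mathbf g_s\|_\Xi+r\|\partial_s\mathbf g_s\|_\Xi\le\Lambda r^{-1/\alpha}(1+r/n)^{H-1}.\tag{5.3}$$

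For $\delta=d'-d$, the beta integral gives
$$\mathbf g_s^{d'}=c_\delta\int_0^\infty t^\delta\,\partial_s\mathbf g_{s-t}\,dt,\qquad c_\delta=\frac{d'}{d(1-d)B(1+\delta,1-d')}=1+O(\delta).$$
Subtract the same formula with $\delta=0$. Then use (5.3) and $|c_\delta t^\delta-1|\le C|\delta|(1+|\log t|)(t^{\delta}+t^{-\delta})$. This completes (a).

The $j$th Taylor coefficient of $\phi$ at zero is $v\cdot\mathbf p_j$, where
$$\mathbf p_j(k)=d\binom{d-1}j\int_0^1\Big(\frac{k-t}n\Big)^jdt .$$
By (5.2), $\|\mathbf p_j\|_\Xi\le\Lambda n^{1-H}$. The $k$th partial sum of $\mathbf p_j$ is a nonzero constant times $n(k/n)^{j+1}$. By inverting a Vandermonde matrix, the coefficients of $\Pi y$ in the basis $\mathbf p_0,\dots,\mathbf p_{q-1}$ are at most $C/n$ times the maximum in (b). This proves (b).

Finally, write $\mathbf g_s=r^{d-1}\sum_{j<q}z^j\mathbf p_j+\mathbf e_s$. The entries of $\mathbf e_s$ are $O(r^{d-1}z^q)$, and (5.2) gives $\|\mathbf e_s\|_\Xi\le\Lambda n^{1-H}r^{d-1}z^q$. Since $\mathbf g_s-\Pi\mathbf g_s=\mathbf e_s-\Pi\mathbf e_s$, part (b) gives (c). ∎

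### 5.2. Proof of Theorem 4

We choose the constants in this order: $\kappa$ small compared with $\chi$, then $\varepsilon_0$ small compared with $\kappa$, and finally $q$ large depending on $\varepsilon'$. Put $\ell=\lceil N^{1-2\varepsilon}\rceil$ and $D=N^{1-\varepsilon'/2}$.

There are $k\le N^\varepsilon$ blocks. Place windows of lengths $n_1,\dots,n_k$ so that their $\ell$-neighborhoods are disjoint and lie in $[D,N-D]$. The assumption on $\sum n_j$ allows this.

**The kernel.** Compute the pilot $\theta^\circ$. Find the peaks above $\sigma^\circ N^{1/\alpha^\circ-\chi/2}$, and keep those whose fitted size satisfies $|\hat J|>\sigma^\circ N^{1/\alpha^\circ-\kappa}$. Write $(\hat\tau,\hat J)$ for the index and fitted size of a retained peak.

For each block, shift time so that its window is $\{1,\dots,n\}$. Let $Y$ denote the observations in that window, and put
$$z_s^d=1_{r(s)\ge\ell}\,\mathbf g_s^d-\Pi\mathbf g_s^d .$$
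Independently for each block, simulate jumps $(\tau_i',J_i')$ with parameter $\theta^\circ$, a standard normal vector $Z'\in\mathbb R^n$, and a uniform variable $W$ on $[1,2]$. The output for the block is
$$B=Y-\Pi Y-\sum\hat J\,z^{d^\circ}_{\hat\tau}+V^\circ,\qquad V^\circ=\sum_{r(\tau_i')\ge\ell}J_i'\,\mathbf g^{d^\circ}_{\tau_i'}+\sigma^\circ N^{-2}WZ' .$$
In terms of the true jumps,
$$B=Y^{\rm in}+V^\circ+\mathcal E,\qquad Y^{\rm in}=\sum_{r(\tau_i)<\ell}J_i\mathbf g_{\tau_i},\qquad\mathcal E=\sum_iJ_iz^d_{\tau_i}-\sum\hat Jz^{d^\circ}_{\hat\tau}.$$
We work on the event of Lemma 5 and the event $|\theta^\circ-\theta|\le N^{-1/4}$. Their complements have probability $O(N^{-c})$.

**Step 1: replace the pilot in the simulated noise.** Condition on the original process. Let $V$ be the simulated noise with $\theta$ in place of $\theta^\circ$. Replacing $\sigma^\circ W$ by $W$ costs $O(N^{-1/4})$ in total variation.

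Use the same points $(\tau_i',U_i')$ for both parameters, and let $\Xi$ be their matrix from Lemma 7 at $\theta$. The conditional covariance of $V$ is at least $\Xi$. Fix a small $\eta'>0$ and define $1/\alpha_\pm=1/\alpha\pm\eta'$. By Lemma 7(a), the quantity $x$ in (2.4) satisfies
$$x^2\le\Lambda N^{-1/2}\sum_\pm\ \sum_{r(\tau_i')\ge\ell}(U_i')^{-2/\alpha_\pm}\,\omega(r(\tau_i'))^2 .$$
We have $\int_\ell^\infty\omega^{\alpha_\pm}\le\Lambda N^{C\eta'}$. So (2.1) gives
$$P(x>N^{-1/8})\le C/N+\Lambda\sum_\pm N^{C\eta'-\alpha_\pm/8}.$$
For small $\eta'$, replacing $V^\circ$ by $V$ therefore costs at most $N^{-c_1}$ per block, with $c_1>0$ independent of $\varepsilon$. We require $\varepsilon_0\le c_1/2$.

**Step 2: the error $\mathcal E$ is small in the norm $\|\cdot\|_\Xi$.** The matrix $\Xi$ is independent of the original process. Condition on it, on the event of Lemma 7. Put $R=N^{1/\alpha-\kappa}$. We split the true jumps into three classes. The interval $[0,N]$ below refers to unshifted time.

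*Jumps outside $[0,N]$.* These have $r\ge D$. By Lemma 7(c) and (2.2), their contribution has norm greater than $N^{-2\varepsilon}$ with probability at most
$$\Lambda N^{4\varepsilon}(n/D)^{q\alpha}\le\Lambda N^{4\varepsilon-q\alpha\varepsilon'/2}.$$
For large $q$ this is at most $N^{-2\varepsilon}$.

*Jumps in $[0,N]$ with $|J|\le R$.* Take $p=\alpha+\eta$. The $j$th partial sum of $\mathbf g_s$ is $f_d(j-s)-f_d(-s)$, and
$$\int|f_d(j-s)-f_d(-s)|^pds=j^{dp+1}\|g_d\|_p^p .$$
Lemma 7(a),(b) therefore give $\int\|z_s^d\|_\Xi^p\,ds\le\Lambda\ell^{-\eta/\alpha}$. By (2.2), the contribution has norm greater than $N^{-2\varepsilon}$ with probability at most
$$\Lambda N^{4\varepsilon-\eta(\kappa-2\varepsilon/\alpha)}.$$
For small $\varepsilon_0$ this is at most $N^{-2\varepsilon}$.

*Jumps in $[0,N]$ with $|J|>R$.* Their expected number is $O(N^{\kappa\alpha})$. By first moment bounds, the following hold for all blocks at once, outside an event of probability $CN^{-c}$:

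- There are at most $N^{3\kappa}$ such jumps, each with $|J|\le N^{1/\alpha+\kappa}$.
- Each is at distance at least $N^{1-4\kappa}$ from all nodes and from all endpoints of the $\ell$-neighborhoods.
- No jump in $[0,N]$ has $\big||J|-R\big|\le C_2N^{1/\alpha-\chi}$, where $C_2$ is a large constant.

Indeed, the expected numbers of violations of the last two properties are $O(N^{\varepsilon-4\kappa+\kappa\alpha})$ and $O(N^{\kappa\alpha+\kappa-\chi})$.

The pilot threshold is $R(1+O(N^{-1/5}))$. By Lemma 5 and (4.2), the retained peaks correspond exactly to the jumps of this class. Each pair satisfies $|\hat\tau-\tau|\le m$.

The distances from such a jump to the nodes lie between $N^{1-4\kappa}$ and $N$. Lemma 7(a),(b) and the formula for the partial sums of $\mathbf g_s$ give
$$\|z^d_\tau\|_\Xi\le N^{-1/\alpha+C\kappa},\qquad\|z^{d^\circ}_{\hat\tau}-z^d_\tau\|_\Xi\le N^{-1/\alpha-1/4+C\kappa},$$
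where the constant in the exponents depends only on $K$. After subtraction of the estimated jumps, this class contributes at most
$$CN^{3\kappa}\big(N^{-\chi+C\kappa}+N^{-1/4+(C+1)\kappa}\big).$$
This is at most $N^{-2\varepsilon}$ for small $\kappa$ and $\varepsilon_0$.

A union bound over the blocks now shows that, with probability at least $1-CN^{-c}$, every block has $\|\mathcal E\|_\Xi\le3N^{-2\varepsilon}$.

**Step 3: remove the errors.** Condition on the original process and on all the variables $\tau_i',U_i',W$. The vectors $V$ of the different blocks are then independent Gaussians, and the errors $\mathcal E$ are fixed. By (2.3), deleting all the errors costs at most $3kN^{-2\varepsilon}+CN^{-c}$ in total variation.

What remains is $Y^{\rm in}+V$ for each block. These vectors are independent, because the $\ell$-neighborhoods are disjoint. Each has the law of a $P^n_\theta$ vector plus an independent $N^{-2}WZ'$. By Lemma 1 and (2.3), deleting that last term costs at most $Cn^{3/2}N^{-2}\le CN^{-1/2}$ per block. ∎

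## 6. Local asymptotic normality and efficiency

Throughout this section $\varepsilon=\varepsilon_0$.

### 6.1. The Fisher information converges

Fix $\theta$ and a unit vector $e$, and put $a_n=(e^TI_ne)^{1/2}$. Let $N^{1-\varepsilon}\le n\le N^{1-\varepsilon/2}$. Apply Theorem 4 with $\varepsilon'=\varepsilon/2$ and as many blocks of length $n$ as possible. Then $kn/N=1+O(N^{-\varepsilon/4})$.

Compare the parameters $\xi$ and $\xi+te/\sqrt N$. Markov kernels contract the Hellinger distance, and
$$\mathrm{Hel}^2(P^{\otimes k},Q^{\otimes k})=2-2\big(1-\tfrac12\mathrm{Hel}^2(P,Q)\big)^k .$$
Using (3.4) at both sample sizes, we obtain
$$\tfrac t2a_N\ge\tfrac t2a_n-C(t^2+N^{-c}).$$
Take $t=N^{-c/2}$. With a new constant $c$, this gives
$$a_N\ge a_n-Cn^{-c}\qquad\text{for }n^{p_1}\le N\le n^{p_2},\tag{6.1}$$
where $p_1=(1-\varepsilon/2)^{-1}$ and $p_2=(1-\varepsilon)^{-1}$.

Start from a large $n$ and iterate (6.1). The sizes reachable in $j$ steps form an interval of integers. The logarithms of its endpoints grow like $p_1^j$ and $p_2^j$, so these intervals cover all sufficiently large integers. The errors along any chain sum to $O(n^{-c})$. Hence
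$$\liminf_Na_N\ge a_n-Cn^{-c}.$$
The sequence $(a_n)$ is bounded by Lemma 2, so it converges. By polarization, $I_n$ converges to a matrix $I$. Lemma 6 shows that $I$ is positive definite.

### 6.2. Block scores

Now take $\varepsilon'$ small compared with $\varepsilon$. Apply Theorem 4 with one block $B_0$ of length $n_0=\lfloor N^{1-\varepsilon'}\rfloor$ and as many blocks $B_1,\dots,B_k$ of length $n=\lceil N^{1-\varepsilon}\rceil$ as possible. Then $k\sim N^\varepsilon$ and $kn/N\to1$.

For a reference parameter $\theta^\circ$, let $s^\circ=S_n(\theta^\circ)/\sqrt n$ and define
$$\psi^\circ=s^\circ1_{|s^\circ|\le\log N}-E_{\theta^\circ}\big[s^\circ1_{|s^\circ|\le\log N}\big],\qquad M^\circ=E_{\theta^\circ}[\psi^\circ s^{\circ T}].$$

**Lemma 8.** Uniformly for $|\xi-\xi^\circ|\le n_0^{-1/2}\log N$ and $|d-d^\circ|\le n_0^{-1/\alpha}\log N$,
$$E_\theta\psi^\circ=\sqrt n\,M^\circ(\xi-\xi^\circ)+o(k^{-1/2}),$$
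and both $M^\circ$ and $\operatorname{Cov}_\theta\psi^\circ$ equal $I_n(\alpha,d)+o(1)$.

*Proof.* By Theorem 2(b), replacing $d$ by $d^\circ$ changes the mean by at most
$$(\log N)^CN^{-(\varepsilon-\varepsilon')(1/2+c)} .$$
Next expand the mean in $\xi$ around $\xi^\circ$. Since $\int|p''|\le Cn$, the remainder is at most $(\log N)^CN^{-(\varepsilon-\varepsilon')}$. For small $\varepsilon'$, both errors are $o(N^{-\varepsilon/2})$.

The fourth moment bound in Lemma 2 shows that $M^\circ$ and $\operatorname{Cov}_{\theta^\circ}\psi^\circ$ equal $I_n(\alpha^\circ,d^\circ)+o(1)$. The distance $\mathrm{TV}(P^n_\theta,P^n_{\theta^\circ})$ is at most a negative power of $N$, and $|\psi^\circ|\le2\log N$. So passing to $\theta$ changes the covariance by $o(1)$. Lemma 3 finishes the proof. ∎

Since $|\psi^\circ|=o(\sqrt k)$, Lindeberg's theorem applies to sums of $\psi^\circ$ over independent blocks.

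### 6.3. Proof of Theorem 1

Fix $\theta$ and $h$, and take $\theta^\circ=\theta$. Let $p_t$ be the density of $P^N_{\xi+th/\sqrt N,\,d}$. Let $E_t$ denote expectation for these data together with the blocks drawn from $\mathcal T$. Put
$$Q=h^TIh,\qquad\Delta=k^{-1/2}\sum_{j=1}^kh\cdot\psi^\circ(B_j),\qquad\zeta_t=\partial_t\log p_t .$$
Theorem 4, Lemma 8 and §6.1 show that, under $E_t$,
$$\Delta\Rightarrow tQ+\sqrt Q\,Z,$$
where $Z$ is standard normal. Lemma 3 and §6.1 show that $E_t\zeta_t^2\to Q$.

Let $\varphi$ be bounded and continuous. The functions $t\mapsto E_t\varphi(\Delta)$ converge pointwise. Their second derivatives are bounded by Lemma 2, so their first derivatives converge too:
$$E_t[\varphi(\Delta)\zeta_t]\to E\big[\varphi(tQ+\sqrt QZ)\sqrt QZ\big].$$
Expanding the square, we get
$$E_t\big(\zeta_t-\varphi(\Delta)\big)^2\to E\big(\sqrt QZ-\varphi(tQ+\sqrt QZ)\big)^2 .$$
Take $\varphi(x)$ to be $x-tQ$ clipped at a large level, and let that level tend to infinity. For all $M$ and $t$ this yields
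$$E_t\big[1_{|\Delta|\le M}(\zeta_t-\Delta+tQ)^2\big]\to0.\tag{6.2}$$

In the space $L^2(dy\,\mathcal T(y,dB))$, consider the curve
$$u_t=1_{|\Delta|\le M}\exp\big(-\tfrac12t\Delta+\tfrac14t^2Q\big)\sqrt{p_t},\qquad0\le t\le1 .$$
Its derivative is $\frac12(\zeta_t-\Delta+tQ)u_t$. The norm of this derivative is uniformly bounded, and by (6.2) it tends to zero for each $t$. Hence $\|u_1-u_0\|\to0$. Since $\Delta$ is tight and $M$ is arbitrary,
$$\log(p_1/p_0)=\Delta-\tfrac12Q+o_P(1)\qquad\text{under }P^N_\theta .$$
At $t=0$, (6.2) gives $h\cdot S_N/\sqrt N=\Delta+o_P(1)$. This proves the expansion and, by the Cramér–Wold device, the asymptotic normality of the score. ∎

### 6.4. Proof of Theorem 3

Draw the blocks of §6.2, and let $\theta^\circ$ be the pilot computed from $B_0$ alone. Define the one-step estimator, in the manner of Le Cam, by
$$\hat\xi=\xi^\circ+\frac1{k\sqrt n}(M^\circ)^{-1}\sum_{j=1}^k\psi^\circ(B_j).$$
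If $M^\circ$ is singular, set $\hat\xi=\xi^\circ$. Every step is scale equivariant, so we may assume $\sigma_N=1$.

By Theorem 4 we may treat the blocks as independent, with laws $P^{n_0}_{\theta_N}$ and $P^n_{\theta_N}$. By Theorem 2(a) and Lemma 6, the hypotheses of Lemma 8 hold for $\theta_N$ and $\theta^\circ$ with probability tending to one. By Lemma 3 and §6.1, $I_n(\alpha_N,d_N)\to I(\alpha,d)$.

Condition on $B_0$, on that event. Lemma 8 and Lindeberg's theorem give
$$\sqrt{kn}\,(\hat\xi-\xi_N)=(M^\circ)^{-1}k^{-1/2}\sum_{j=1}^k\big(\psi^\circ(B_j)-E_{\theta_N}\psi^\circ\big)+o(1)\ \Rightarrow\ \mathcal N(0,I^{-1}).$$
Since $kn/N\to1$, the theorem follows on changing coordinates from $\xi$ to $\vartheta$. ∎
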